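\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\inner}[2]{\langle{#1},{#2}\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{\textbf{A large-step proximal approach to deterministic parallel convex
optimization, with complexity $\Theta(n\ln(1/\eps))$ up to $e^{\sqrt n}$ processors}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1994 Nemirovski asked how many rounds are needed to minimize a nonsmooth convex
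function of $n$ variables when $K$ oracle calls can be made in each round. We answer
this question for deterministic methods. On every convex body, for every $K$ and
every relative accuracy $\eps\le 1/(10n^2)$, the optimal number of rounds is, up to
absolute constants,
\[
1+\frac{n\ln(1/\eps)}{\kappa},\qquad \kappa=1+\frac{\ln^2K}{n+\ln K}.
\]
Thus $e^{\sqrt n}$ processors save at most a constant factor over a single one. On
the cube we also prove the lower bound $\Omega(n\ln(1/\eps)/\ln(2nK))$ for all
$\eps$ below an absolute constant, which removes the cube root from Nemirovski's
bound. For polynomial $K$, the dependence on the dimension in earlier lower bounds
did not exceed $\sqrt n$. Our resisting oracle answers each query by one large
proximal step in the space of slopes, with a closed-loop choice of the proximal
parameter. The matching upper bound comes from a weak net for the convex subsets of a
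convex body.
\end{abstract}

\section*{Introduction}

Let $X\subset\R^n$ be a convex body, and let $f:X\to[0,1]$ be convex and continuous.
We consider the problem
\begin{equation}\label{eq:problem}
\mbox{find } x\in X \mbox{ such that } f(x)-\min_X f\le\eps .
\end{equation}
A deterministic $K$-parallel method works in rounds. In each round it chooses a batch
of at most $K$ points of $X$, as a function of the previous answers, and receives the
value and the subdifferential of $f$ at these points. Computation is free. We denote
by $\CC(X,K,\eps)$ the least number of rounds in which such a method solves
\eqref{eq:problem} for every $f$. The letters $c,C$ stand for positive absolute
constants.

For the cube and $K=1$, the complexity is of order $n\ln(1/\eps)$, see \cite{NY}.
Nemirovski \cite{Nem} asked how far it drops when $K>1$, and proved
\begin{equation}\label{eq:nem}
\CC([-1,1]^n,K,\eps)\ge c\Big(\frac{n}{\ln(2nK)}\Big)^{1/3}\ln(1/\eps).
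\end{equation}
This left open whether the exponent $1/3$ can be raised to $1$. Bounds of this type
were later obtained for randomized methods and in other geometries
\cite{BS,DG,NSB}. Bubeck, Jiang, Lee, Li and Sidford \cite{BJLLS} reached the
exponent $1/2$: for Lipschitz functions on the Euclidean ball and polynomial $K$, the
subgradient method is optimal during roughly $\sqrt{n/\ln^3n}$ rounds. To our
knowledge, no better dependence on $n$ was known, even for deterministic methods. The
parallel methods of \cite{DBW,BJLLS,CGJS,JST}, which beat the sequential ones at
moderate accuracy, all rest on random smoothing.

The construction behind these lower bounds is a function
$\max_{j\le N}\{\inner{v_j}{x}-j\tau\}$, whose offsets $j\tau$ are prescribed in
advance. They must hide the later pieces from the earlier queries, and their sum must
stay below the final gap. This conflict limits the number of rounds.

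We replace the prescribed offsets by a feedback rule. It resembles a rule of Attouch,
Marques Alves and Svaiter \cite{AMS}, who build on the large-step condition of
Monteiro and Svaiter \cite{MS}. In their work the index $\lambda$ of the resolvent of
a maximal monotone operator $A$ is an unknown, determined by
$\lambda|(I+\lambda A)^{-1}x-x|=\theta$. The resulting step is long enough to make
progress and short enough to keep an error term under control. We give a rule of this
kind to the \emph{oracle}. Let $W$ be the Fenchel conjugate of the data revealed so
far, and let $v$ be a slope common to the whole batch. The query $q$ is answered
through the affine function $\inner{u_q}{\cdot}-W(u_q)$, where
\begin{equation}\label{eq:loop}
\left\{
\begin{array}{l}
u_q=\big(I+\lambda(\partial W-q)\big)^{-1}v,\qquad \lambda>0,\\[6pt]
|u_q-v|=\theta .
\end{array}\right.
\end{equation}
Unlike \cite{AMS}, we prescribe the length of the step without the factor $\lambda$,
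as in the ball oracle of \cite{Ball}. Because the step is long, recording the answer
changes $W$ only on an exponentially small set of slopes, so that almost nothing is
lost from one round to the next. Because it is short compared with $v$, the $K$
answers act together like a single cutting plane.

The results are the following. Throughout,
\begin{equation}\label{eq:kappa}
\kappa=1+\frac{\ln^2K}{n+\ln K}.
\end{equation}

Theorem \ref{th:cube} raises the exponent in \eqref{eq:nem} from $1/3$ to $1$.

Theorem \ref{th:ball} shows that, on the Euclidean ball, the subgradient method
remains optimal among deterministic $K$-parallel methods during $cn/\kappa$ rounds.
For $K\le e^{\sqrt n}$ this is the same range as for sequential methods.

Theorems \ref{th:lower} and \ref{th:upper} give matching bounds on every convex body.
Together they form our main result, Theorem \ref{th:main}: for $\eps\le1/(10n^2)$ and
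every $K$, the complexity is of order $1+n\ln(1/\eps)/\kappa$, with no logarithmic
loss.

The threshold $e^{\sqrt n}$ has a precedent in discrete geometry, namely
Matou\v{s}ek's lower bound $\exp(c\sqrt n)$ on the size of weak nets for convex sets
\cite{Mat}. A lower bound for \eqref{eq:problem} needs more than such a statement,
since all the cuts must come from one convex function with controlled slopes and
values. Our upper bound does go through weak nets (Theorem \ref{th:net}).

\section{Study of one large proximal step}

We write $|\cdot|$ for the Euclidean norm. Let $\phi:\R^n\to\R$ be convex, and set
$J_\lambda=(I+\lambda\partial\phi)^{-1}$. We first put \eqref{eq:loop} in variational
form.

\begin{proposition}
Let $v\in\R^n$ and $\theta>0$. If $|J_\lambda v-v|=\theta$ for some $\lambda>0$, then
$J_\lambda v$ minimizes $\phi$ on the ball $\{u:|u-v|\le\theta\}$. Otherwise
$J_\lambda v$ stays in this ball, and each of its cluster points as
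$\lambda\to\infty$ minimizes $\phi$ on the ball.
\end{proposition}

\begin{proof}
The point $J_\lambda v$ minimizes $\phi+|\cdot-v|^2/(2\lambda)$. Hence, for $u$ in
the ball,
\[
\phi(J_\lambda v)\le\phi(u)+\frac{\theta^2-|J_\lambda v-v|^2}{2\lambda}.
\]
This gives the first claim. The curve $\lambda\mapsto J_\lambda v$ is continuous and
tends to $v$ as $\lambda\to0$ \cite[Proposition 1.1]{AMS}. In the second case it
therefore stays in the ball, and we let $\lambda\to\infty$.
\end{proof}

Now let $\norm\cdot$ be any norm, with unit ball $B$ and dual norm $\norm\cdot_*$.
A \emph{large step} for $\phi$, from $v$ and of length $\theta$, is a point at which
\[
\phi_\theta(v)=\min\{\phi(u):\norm{u-v}_*\le\theta\}
\]
is attained. For $0<\delta<1$, we call a probability measure $\pi$ on $\R^n$
\emph{$(\theta,\delta)$-concentrated} if $\pi(E)\pi(E')\le\delta^2$ for all Borel
sets $E,E'$ at $\norm\cdot_*$-distance at least $\theta$. One large step from a
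typical point then does at least as well as nearly every point.

\begin{lemma}\label{lm:step}
If $\pi$ is $(\theta,\delta)$-concentrated, then for all $v$ outside a set of
$\pi$-measure at most $\delta$,
\[
\pi\{u:\phi(u)<\phi_\theta(v)\}\le\delta .
\]
\end{lemma}

\begin{proof}
Let $\tau=\inf\{t:\pi\{\phi\le t\}>\delta\}$ and $E=\{\phi\le\tau\}$. Then
$\pi(E)\ge\delta$ and $\pi\{\phi<\tau\}\le\delta$. The points at distance more than
$\theta$ from the closed set $E$ have measure at most $\delta^2/\pi(E)\le\delta$.
Every other point $v$ satisfies $\phi_\theta(v)\le\tau$.
\end{proof}

We use two measures. The first is the standard Gaussian measure $\gamma$. The second
is the law $\pi_r$ of the mean of $r$ independent vectors drawn uniformly from
$\{\pm e_1,\dots,\pm e_n\}$.

\begin{lemma}\label{lm:conc}
The following properties hold.

i) For the Euclidean norm, $\gamma$ is $(\theta,e^{-\theta^2/8})$-concentrated.

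ii) For $\norm\cdot_*=\norm\cdot_1$, the measure $\pi_r$ is
$(\theta,e^{-r\theta^2/8})$-concentrated.

iii) If $G$ is closed and convex and $\gamma(G)\ge3/4$, then $0\in G$ and
$\gamma(10G)\ge0.99$.
\end{lemma}

\begin{proof}
$i)$ This follows from the classical inequality
$\gamma(E)\int e^{d(u,E)^2/4}\,d\gamma(u)\le1$, see \cite{Mau}.

$ii)$ Changing one of the $r$ vectors changes the $\ell_1$-distance to $E$ by at most
$2/r$. Let $a$ be the mean of this distance. The bounded differences inequality
\cite{McD} gives $\pi_r(E)\le e^{-ra^2/2}$ and
$\pi_r(E')\le e^{-r(\theta-a)_+^2/2}$. The product is at most $e^{-r\theta^2/4}$.

$iii)$ The set $G$ contains the centered ball of radius $1/2$, since otherwise it
would lie in a half-space of measure less than $0.7$. So the complement of $10G=G+9G$
is at distance at least $9/2$ from $G$. By $i)$, its measure is at most
$\frac43e^{-81/16}<0.01$.
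\end{proof}

\section{Construction of resisting oracles}

Fix $K$ and a norm. An \emph{$(N,\eps)$-resisting oracle} is a strategy with the
following properties. It receives successively $N$ nonempty batches
$Q_1,\dots,Q_N\subset\R^n$ of at most $K$ points. After $Q_j$ it produces a convex
$1$-Lipschitz function $f_j:\R^n\to\R$. Whatever the batches, the last function $f_N$
coincides with $f_j$ near each point of $Q_j$, and there is a \emph{level}
$m\in[-1,0]$ such that
\[
f_N\ge m\ \mbox{ on } Q_1\cup\dots\cup Q_N,\qquad \min_Bf_N\le m-\eps .
\]
The oracle has \emph{level zero} if one can always take $m=0$.

\begin{lemma}\label{lm:reduction}
Suppose that $B\subset X\subset\rho B$ and that an $(N,\eps')$-resisting oracle
exists. Then $\CC(X,K,\eps)\ge N$ for every $\eps<\eps'/(5\rho)$.
\end{lemma}

\begin{proof}
Take a method with $N-1$ rounds, and treat its output as the batch $Q_N$. Answer
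round $j$ according to $(f_j+3\rho)/(5\rho)$. These are also the answers for
$f=(f_N+3\rho)/(5\rho)$. The function $f_N$ is negative at some point of $X$ and at
least $-1$ at another. Hence $-3\rho\le f_N\le2\rho$ on $X$, and $f$ maps $X$ into
$[0,1]$. The error of the output is at least $\eps'/(5\rho)$.
\end{proof}

The same proof applies to any oracle whose answer depends only on the restriction of
$f$ to an arbitrarily small neighborhood of the query. Note also that
$\CC(X,K,\eps)\ge1$ for $\eps<1/2$, as one sees from two affine functions $f$ and
$1-f$ with range $[0,1]$.

Our oracles keep a finite \emph{record} $\RR\subset\R^n\times\R$, which only grows.
Its conjugate is
\[
W(u)=\max_{(y,t)\in\RR}\ \{\inner uy-t\},
\]
with $W=-\infty$ if $\RR$ is empty. Thus $\inner u\cdot-W(u)$ is the highest affine
function of slope $u$ lying below the record, and $-W(0)$ is the smallest recorded
height. Between rounds we may add further pairs to $\RR$, called \emph{anchors}, to
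keep the future answers low.

\medskip
\noindent\fbox{\begin{minipage}{0.96\textwidth}
{\bf Algorithm 1:} One round of the large-step oracle
\begin{itemize}
\item[(0)] Let a nonempty record with conjugate $W$, a batch $Q$, a base slope $v$
and a step length be given;
\item[(1)] for each $q\in Q$, let $u_q$ be a large step from $v$ for
$\phi^q=W-\inner\cdot q$, and set $\ell_q=\inner{u_q}{\cdot}-W(u_q)$;
\item[(2)] add all the pairs $(q,\ell_q(q))$, $q\in Q$, to the record.
\end{itemize}
\end{minipage}}
\medskip

A point that is queried in several rounds is counted as a new query each time.

\begin{proposition}\label{pr:round}
Let $\pi$ be $(\theta,\delta)$-concentrated. Run Algorithm 1 with step length
$\theta$, and let $W^+$ be the new conjugate. For all base slopes $v$ outside an
exceptional set of $\pi$-measure at most $K\delta$, we have
$\pi\{W^+\ne W\}\le K\delta$.
\end{proposition}

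\begin{proof}
Since $\ell_q(q)=-\phi^q_\theta(v)$, the inequality $\inner uq-\ell_q(q)>W(u)$ is
equivalent to $\phi^q(u)<\phi^q_\theta(v)$. Apply Lemma \ref{lm:step} to each
$\phi^q$, and take the unions over $q\in Q$.
\end{proof}

\begin{proposition}\label{pr:consistent}
Let $\Lambda,\eps'>0$. Suppose that Algorithm 1 can be run for $N$ rounds so that,
whatever the batches, there are $m\in[-\Lambda,0]$ and $x^*\in B$ with
\[
\norm{u_q}_*\le\Lambda,\qquad \ell_q(q)\ge m,\qquad \ell_q(x^*)\le m-\Lambda\eps'
\]
for all queries $q$. Then an $(N,\eps)$-resisting oracle exists for each
$\eps<\eps'$. It has level zero if $m$ is always $0$.
\end{proposition}

\begin{proof}
Put $\eta=(\eps'-\eps)/N$ and
$f_j=\max_{i\le j}\max_{q\in Q_i}\{\ell_q/\Lambda+(N-i)\eta\}$. Let $q\in Q_j$ and
$q'\in Q_i$ with $i>j$. The pair $(q,\ell_q(q))$ is in the record when $\ell_{q'}$ is
chosen, so $\ell_{q'}(q)\le\ell_q(q)$. The piece of $f_N$ indexed by $q'$ is
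therefore strictly below $f_j$ at $q$. Hence $f_N=f_j$ near $q$. The remaining
requirements hold with level $m/\Lambda$.
\end{proof}

Oracles of level zero can be chained. The following form of this familiar argument
is proved in the Appendix.

\begin{lemma}\label{lm:chain}
Let $\eps\le1$. If there is an $(N,\eps)$-resisting oracle of level zero, then for
every $p\ge1$ there is a $(pN,(\eps/10)^{2p})$-resisting oracle of level zero.
\end{lemma}

It gives a first bound, which will take care of very large $K$.

\begin{proposition}\label{pr:packing}
If $B\subset X\subset\rho B$ and $\eps<1/(5\rho)$, then
\[
\CC(X,K,\eps)\ge c\,\frac{n}{n+\ln K}\,\ln\frac1{5\rho\eps}.
\]
\end{proposition}

\begin{proof}
Let $r=K^{-1/n}/2$. By comparison of volumes, some $x\in B$ is at distance at least
$r$ from all the points of a given batch. The function $\norm{\cdot-x}-r$ defines a
$(1,r)$-resisting oracle of level zero. By Lemmas \ref{lm:chain} and
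\ref{lm:reduction}, $\CC\ge p$ for every integer $p$ with
$5\rho\eps<(20K^{1/n})^{-2p}$. Together with $\CC\ge1$, this proves the claim.
\end{proof}

\section{The case of the cube}

\begin{theorem}\label{th:cube}
For all $n,K\ge1$ and $0<\eps\le10^{-5}$,
\[
\CC([-1,1]^n,K,\eps)\ge c\,\frac{n}{\ln(2nK)}\,\ln(1/\eps).
\]
\end{theorem}

\begin{proof}
We use the norm $\norm\cdot_\infty$. Set $r=\lceil128\ln(4nK)\rceil$ and
$T=\lfloor n/(16r)\rfloor$. If $T=0$, then $n+\ln K\le C\ln(2nK)$, and Proposition
\ref{pr:packing} gives the result. Assume that $T\ge1$. By Lemma \ref{lm:conc},
$\pi_r$ is $(1/4,\delta)$-concentrated with $\delta=1/(4nK)$.

Start from the single anchor $(0,0)$, so that $W=0$ initially and $W\ge0$ always. Run
$T$ rounds of Algorithm 1 with step length $1/4$. In each round, the base slope is
the mean of a list of $r$ signed coordinate vectors. Call an entry of the list
\emph{repeated} if its coordinate has already occurred, in this list or in an earlier
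one. At most $Tr\le n/16$ coordinates are ever used. By Markov's inequality, a random
list has more than $r/4$ repeated entries with probability at most $1/4$. Its mean is
exceptional in Proposition \ref{pr:round} with probability at most $K\delta\le1/4$.
We choose a list for which neither happens.

After $T$ rounds, $\pi_r\{W\ne0\}\le TK\delta\le1/4$. As $\pi_r$ is symmetric, there
is $u$ with $W(u)=W(-u)=0$. By convexity $W(0)\le0$, and so $\ell_q(q)\ge0$ for all
queries.

Define $x^*\in[-1,1]^n$ by giving each used coordinate the sign opposite to that of
its first occurrence, with modulus one, and by setting the others to zero. Every base
slope satisfies $\inner v{x^*}\le-3/4+1/4$. Since $W\ge0$ and
$\norm{u_q-v}_1\le1/4$,
\[
\ell_q(x^*)\le\inner{u_q}{x^*}\le-1/4,\qquad\norm{u_q}_1\le5/4 .
\]
Proposition \ref{pr:consistent} yields a $(T,1/6)$-resisting oracle of level zero. By
Lemmas \ref{lm:chain} and \ref{lm:reduction}, $\CC\ge pT$ whenever $5\eps<60^{-2p}$.
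For $\eps\le10^{-5}$ we can take $p\ge c\ln(1/\eps)$, and $T\ge n/(32r)$.
\end{proof}

\section{Lower bounds without logarithmic loss}

On the cube we bounded $\inner{u_q-v}{x^*}$ by its worst case. We now keep a
probability measure of candidates for $x^*$, for most of which this term is much
smaller. The norm is Euclidean throughout this section. Set
\begin{equation}\label{eq:param}
s=\max\Big\{50,\frac{8\ln(nK)}{\sqrt n}\Big\},\quad k=70s^2,\quad
\theta^2=2s\sqrt n,\quad\delta=e^{-s\sqrt n/4},\quad
T_*=\Big\lfloor\frac n{10k}\Big\rfloor .
\end{equation}
Until Subsection \ref{ss:rates} we assume that
\begin{equation}\label{eq:range}
s\le\sqrt n/1000 .
\end{equation}
Then $s\sqrt n/8\ge\max\{\ln(nK),k\}$, and $\ln K\le n$. It follows that
\begin{equation}\label{eq:conseq}
nK\delta\le e^{-k},\qquad k\le n/20,\qquad\theta\le\sqrt n,\qquad
T_*\ge\frac n{20k}\ge\frac{cn}\kappa .
\end{equation}
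By Lemma \ref{lm:conc}, $\gamma$ is $(\theta,\delta)$-concentrated.

\subsection{The measure of the candidates}

Let $P$ be a convex body. Let $\mu$ be the probability measure on $P$ with density
proportional to $e^{-|x-z|^2/(2\sigma^2)}$, and let $b$ be its barycenter. By the
Brascamp--Lieb inequality \cite{BL}, $\mu$ and all its exponential tilts have
covariance at most $\sigma^2I$. Hence $\int|x-b|^2d\mu\le n\sigma^2$ and
$\int e^{\inner u{x-b}}d\mu\le e^{\sigma^2|u|^2/2}$ for all $u$. In particular,
\begin{equation}\label{eq:tail}
\mu\{x:\inner u{x-b}>t\sigma|u|\}\le e^{-t^2/2}\qquad(t\ge0).
\end{equation}
If $b_E$ is the barycenter of $\mu(\cdot\,|E)$, Jensen's inequality gives
$\mu(E)e^{\inner u{b_E-b}}\le e^{\sigma^2|u|^2/2}$. Taking $u=(b_E-b)/\sigma^2$, we
obtain
\begin{equation}\label{eq:bary}
|b_E-b|^2\le2\sigma^2\ln(1/\mu(E)).
\end{equation}

We also need $\mu$ to be spread out, which we ensure by a second feedback rule, this
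time for $\sigma$. Define
\begin{equation}\label{eq:V}
V(P,\sigma)=\sigma^{-n/2}\max_{z\in\R^n}\int_Pe^{-|x-z|^2/(2\sigma^2)}dx
\ \le\ (2\pi\sigma)^{n/2}.
\end{equation}
Call $(P,\sigma)$ \emph{balanced} if $V(P,\sigma/2)\le V(P,\sigma)$. If we halve
$\sigma$ as long as the pair is not balanced, then $V$ increases at each halving. By
\eqref{eq:V}, this process stops.

\begin{lemma}\label{lm:spread}
Let $(P,\sigma)$ be balanced, and let $\mu$ be defined with a maximizer $z$ in
\eqref{eq:V}. Then every ball of radius $\sigma\sqrt n/4$ has $\mu$-measure at most
$e^{-n/5}$.
\end{lemma}

\begin{proof}
Let $U$ be such a ball, with center $y$, and let $Z=\sigma^{n/2}V(P,\sigma)$ be the
normalizing constant of $\mu$. Then
\[
Z\mu(U)\le\vol(P\cap U)\le e^{n/8}\int_Pe^{-2|x-y|^2/\sigma^2}dx
\le e^{n/8}2^{-n/2}Z\le e^{-n/5}Z. \qedhere
\]
\end{proof}

\subsection{Analysis of one stage}

A \emph{state} is a tuple $(\RR,P,\sigma,\beta,m)$, where $\beta>0$ is the scale of
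the slopes and $m\in\R$. It is \emph{admissible} if $(P,\sigma)$ is balanced and
\begin{equation}\label{eq:adm}
\gamma\{v:W(\beta v)\le\beta\inner vy-m\}\ge0.99\qquad\mbox{for every }y\in P .
\end{equation}
Condition \eqref{eq:adm} says that most affine functions with slope $\beta v$ and
value $m$ at $y$ lie below the record.

\begin{proposition}\label{pr:stage}
Let $(\RR,P,\sigma,\beta,m)$ be admissible, $\Delta=\beta\sigma\sqrt n$, and
$1\le T\le T_*$. Any $T$ successive batches can be answered by Algorithm 1 so as to
reach an admissible state $(\RR',P',\sigma',\beta/10,m-18\Delta)$ with the following
properties:
\begin{enumerate}
\item[(a)] $P'\subset P$, $\sigma'\le\sigma$, and
$V(P',\sigma')\ge e^{-n/8}V(P,\sigma)$;
\item[(b)] for each query $q$ of these batches, $|u_q|\le3\beta\sqrt n$ and
$\ell_q\le m-s\Delta$ on $P'$;
\item[(c)] every height recorded in $\RR'$ is at least $m-18\Delta$.
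\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mu$ be as in Lemma \ref{lm:spread}. Let $P_0$ be the set of points of $P$
within distance $2\sigma\sqrt n$ of its barycenter, so that $\mu(P_0)\ge3/4$. We
construct convex bodies $P_0\supset P_1\supset\dots\supset P_T$ such that
\begin{equation}\label{eq:loss}
\mu_j(P_{j+1})\ge e^{-k},\qquad\mbox{where }\mu_j=\mu(\cdot\,|P_j).
\end{equation}
Let $b_j$ be the barycenter of $\mu_j$. The estimates \eqref{eq:tail} and
\eqref{eq:bary} apply to each $\mu_j$.

\emph{Choice of the base slope.} Suppose that $P_j$ is constructed, with $j<T$, and
that the next batch $Q$ is given. Add the anchor $(b_j,m)$ to the record. Define
\[
g(v)=\mu_j\{x:\inner v{x-b_j}\le-2s\sigma\sqrt n\}.
\]
By \eqref{eq:loss}, $\mu(P_j)\ge\frac34e^{-n/10}\ge2e^{-n/5}$. Lemma \ref{lm:spread}
then shows that $|x-b_j|\ge\sigma\sqrt n/4$ on a set of $\mu_j$-measure at least
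$1/2$. A standard normal variable is below $-8s$ with probability at least
$e^{-64s^2}$. By Fubini's theorem,
\[
\int g\,d\gamma\ge\tfrac12e^{-64s^2}\ge100\,e^{-k}.
\]
Apply Proposition \ref{pr:round} to the image of $\gamma$ under $v\mapsto\beta v$,
with step length $\beta\theta$. The set of $v$ such that $\beta v$ is exceptional or
$|v|>2\sqrt n$ has measure at most $K\delta+e^{-n/2}\le2e^{-k}$. Since $g\le1$, there
is $v$ outside this set with $g(v)\ge2e^{-k}$. Run Algorithm 1 with base slope
$\beta v$ and step length $\beta\theta$. Then $|u_q|\le3\beta\sqrt n$.

\emph{The surviving candidates.} Set
\[
P_{j+1}=\{x\in P_j:\ell_q(x)\le m-s\Delta\mbox{ for all }q\in Q\}.
\]
The anchor gives $\ell_q(b_j)\le m$, and hence
\[
\ell_q(x)\le m+\beta\inner v{x-b_j}+\inner{u_q-\beta v}{x-b_j}.
\]
The middle term is at most $-2s\Delta$ on a set of $\mu_j$-measure $g(v)$. By
\eqref{eq:tail}, the last term exceeds $s\Delta$ on a set of $\mu_j$-measure at most
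$\exp(-s^2n/(2\theta^2))=\delta$. Therefore
$\mu_j(P_{j+1})\ge g(v)-K\delta\ge e^{-k}$, which is \eqref{eq:loss}.

After $T$ rounds put $P'=P_T$, and obtain $\sigma'$ by halving $\sigma$ until the
pair is balanced. We have $V(P',\sigma')\ge V(P',\sigma)\ge\mu(P_T)V(P,\sigma)$ and
$\mu(P_T)\ge\frac34e^{-n/10}\ge e^{-n/8}$. This proves (a) and (b).

\emph{The effect of the anchors.} By \eqref{eq:bary} and \eqref{eq:loss},
\begin{equation}\label{eq:holder}
|b_i-b_j|^2\le2k\sigma^2|i-j|\qquad(0\le i,j\le T).
\end{equation}
Under $\gamma$, the increments of the Gaussian process
$j\mapsto\inner v{b_j-b_0}$ thus have variances at most those of
$\sigma\sqrt{2k}$ times a standard Brownian motion. By the Sudakov--Fernique
comparison theorem \cite{AT}, the expected maxima are ordered in the same way:
\[
\int\max_{0\le j\le T}\inner v{b_j-b_0}\,d\gamma(v)\le\sigma\sqrt{2kT}
\le\sigma\sqrt{n/5}.
\]
This maximum is nonnegative, so it exceeds $10\sigma\sqrt n$ with probability at most
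$0.05$. Fix $y\in P'$. Since $|b_0-y|\le4\sigma\sqrt n$, the quantity
$\inner v{b_0-y}$ exceeds $8\sigma\sqrt n$ with probability at most $0.03$.

\emph{Admissibility.} Let $W'$ be the conjugate of the final record $\RR'$. The $T$
calls to Algorithm 1 change the function $v\mapsto W(\beta v)$ on sets of total
measure at most $TK\delta\le0.01$. Outside these sets, only the anchors change it.
Using \eqref{eq:adm} at the point $b_0$, we get
\[
W'(\beta v)\le\beta\max_{0\le j\le T}\inner v{b_j}-m
\]
on a set of measure at least $0.98$. By the previous paragraph, the closed convex set
\[
G=\{v:W'(\beta v)\le\beta\inner vy-(m-18\Delta)\}
\]
has measure at least $0.9$. We apply Lemma \ref{lm:conc} $iii)$. The relation
$0\in G$ is (c). The inequality $\gamma(10G)\ge0.99$ is \eqref{eq:adm} for the new
state.
\end{proof}

\subsection{Complexity estimates}\label{ss:rates}

The initial state has an empty record, $P=B$, $\sigma_0=1/(2\sqrt n)$, $\beta_0=1$
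and $m_0=0$. The integral in \eqref{eq:V} is then an even log-concave function of
$z$, and we take the maximizer $z=0$. Markov's inequality gives
\begin{equation}\label{eq:V0}
V(B,\sigma_0)\ge\tfrac34(2\pi\sigma_0)^{n/2}.
\end{equation}
By \eqref{eq:V} the pair $(B,\sigma_0)$ is balanced, so the state is admissible.

If \eqref{eq:range} fails, then $n\le C$ or $\ln K\ge cn$. In both cases
\begin{equation}\label{eq:bigK}
\kappa\ge c\,(n+\ln K).
\end{equation}

\begin{theorem}\label{th:ball}
Let $0<\eps<1/2$. A deterministic $K$-parallel method that minimizes every convex
$1$-Lipschitz function over the Euclidean unit ball to accuracy $\eps$ needs at least
$c\min\{\eps^{-2},n/\kappa\}$ rounds, even if it may query anywhere in $\R^n$.
\end{theorem}

\begin{proof}
At least one round is needed, so by \eqref{eq:bigK} we may assume \eqref{eq:range}.
Run one stage of $T\le T_*$ rounds from the initial state. Here $P_0=B$ and $b_0=0$.
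By \eqref{eq:holder}, the point $x^*=b_T\in P'$ satisfies
$|x^*|\le R:=12s\sigma_0\sqrt T$. Apply Proposition \ref{pr:consistent} for the norm
$|\cdot|/R$, with $\Lambda=3R\sqrt n$ and $m=-18\sigma_0\sqrt n$. By (b) and (c), we
can take
\[
\eps'=\frac{(s-18)\sigma_0}{3R}>\frac1{60\sqrt T}.
\]
After a dilation, we obtain a $(T,1/(60\sqrt T))$-resisting oracle for the Euclidean
norm. Treating the output as a last batch, we see that at least $T$ rounds are needed
whenever $T\le T_*$ and $T<(60\eps)^{-2}$. We conclude by \eqref{eq:conseq}.
\end{proof}

\begin{theorem}\label{th:lower}
For every convex body $X\subset\R^n$, every $K\ge1$ and $0<\eps\le1/(10n^2)$,
\[
\CC(X,K,\eps)\ge c\,n\ln(1/\eps)/\kappa .
\]
\end{theorem}

\begin{proof}
The complexity is invariant under invertible affine maps. By John's theorem, we may
assume that $B\subset X\subset nB$. The hypothesis on $\eps$ gives
$5n^{3/2}\eps<\eps^{1/4}$. If \eqref{eq:range} fails, the result follows from
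\eqref{eq:bigK} and Proposition \ref{pr:packing}.

Assume \eqref{eq:range}, and run stages $i=0,\dots,p$ of $T_*$ rounds each. Denote
their parameters by $\sigma_i$, $\beta_i=10^{-i}$, $m_i$ and $\Delta_i$. By
\eqref{eq:V}, \eqref{eq:V0} and (a),
$(\sigma_p/\sigma_0)^{n/2}\ge\frac34e^{-pn/8}$, and hence
\[
\sigma_p\ge\frac{e^{-p/4}}{4\sqrt n}.
\]
Let $m=m_{p+1}$ be the final level. Since $\Delta_{i+1}\le\Delta_i/10$, we have
$m_i-20\Delta_i\le m\le0$ for all $i$. In particular $m\ge-10$. By (c), every query
satisfies $\ell_q(q)\ge m$. Let $x^*$ be a point of the last body. By (b), every
query of stage $i$ satisfies
\[
\ell_q(x^*)\le m_i-s\Delta_i\le m-30\Delta_i\le m-30\Delta_p .
\]
Proposition \ref{pr:consistent} applies with $\Lambda=3\sqrt n$, because
\[
30\Delta_p/\Lambda=10\beta_p\sigma_p\ge2\cdot13^{-p}/\sqrt n .
\]
It yields a $((p+1)T_*,13^{-p}/\sqrt n)$-resisting oracle. Take
$p=\lfloor\ln(1/\eps)/(4\ln13)\rfloor$, so that
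$13^{-p}\ge\eps^{1/4}>5n^{3/2}\eps$. Lemma \ref{lm:reduction} gives
$\CC\ge(p+1)T_*$, and \eqref{eq:conseq} ends the proof.
\end{proof}

\begin{remark}{\rm
These results separate deterministic and randomized methods by a polynomial factor.
Let $K$ be a sufficiently large polynomial in $n$. On the Euclidean ball with
$\eps=n^{-1/2}$, the randomized method of \cite{BJLLS} uses $n^{2/3}$ rounds up to
logarithms, whereas Theorem \ref{th:ball} requires $cn$. For $\ell_\infty$-Lipschitz
functions on the cube and a small constant $\eps$, the method of \cite{CGJS} uses
$n^{1/3}$ rounds up to logarithms, whereas the oracle in the proof of Theorem
\ref{th:cube} resists for $cn/\ln n$ rounds.}
\end{remark}

\section{A matching parallel cutting-plane method}

\subsection{Weak nets in a convex body}

We use two published results. The first is the $\eps$-net theorem \cite{HW,BEHW}.
Given a probability measure, a family of sets of VC-dimension at most $d$, and
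$0<\eta\le1/2$, an independent sample of size $\lceil Cd\eta^{-1}\ln(1/\eta)\rceil$
meets, with positive probability, every member of measure at least $\eta$. (Our
families are semialgebraic, so the usual measurability condition holds.) The second
is Kupavskii's theorem \cite{Kup}: the family of polytopes in $\R^n$ with at most
$M\ge2$ vertices has VC-dimension at most $Cn^2M\ln M$.

Let $D$ be a bounded convex set of positive volume, with uniform probability measure
$\mu_D$. Let $D_h$ be the convex set of all $z$ such that $\mu_D(H)\ge e^{-h}$ for
every closed half-space $H$ containing $z$.

\begin{lemma}\label{lm:depth}
Let $r\ge1$ be an integer and $h=2+18n/r$. The mean of $2r$ independent uniform
points of $D$ belongs to $D_h$ with probability at least $1/2$.
\end{lemma}

\begin{proof}
Let $S,S'$ be independent sums of $r$ such points. Their density $p$ is log-concave
and bounded. Put $\bar p=\sup p$.

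Consider a half-space $H=\{x:\inner ax\ge t\}$ with $\mu_D(H)<e^{-h}$. The function
$\psi(\tau)=-\ln\mu_D\{x:\inner ax\ge\tau\}$ is nondecreasing, and it is convex by
the Brunn--Minkowski inequality. For $x$ uniform in $D$, the variable
$\psi(\inner ax)$ is standard exponential. If $S/r\in H$, then by convexity the sum
of the $r$ corresponding exponential variables exceeds $rh$. Hence
\begin{equation}\label{eq:half}
\Prob(S/r\in H)\le2^re^{-rh/2}\le e^{-9n}.
\end{equation}
Let $z\notin D_h$, and choose such an $H$ containing $z$. If $y+y'=2rz$, then $y/r$
or $y'/r$ lies in $H$. By \eqref{eq:half}, the density of $S+S'$ satisfies
\begin{equation}\label{eq:conv}
(p*p)(2rz)\le2\bar p\,e^{-9n}.
\end{equation}

The convex set $E=\{p\ge e^{-6n}\bar p\}$ has volume at most $e^{6n}/\bar p$.
Integrating $\sqrt{p(x)p(y)}\le p((x+y)/2)$ in $x$, we get
$\int\sqrt{p\,\bar p}\le2^n$. Thus $\Prob(S\notin E)\le(2e^{-3})^n<0.1$, and
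$S+S'\in2E$ with probability at least $0.8$. By \eqref{eq:conv}, the probability that
$S+S'\in2E$ and $(S+S')/(2r)\notin D_h$ is at most $2(2e^{-3})^n<0.2$.
\end{proof}

\begin{theorem}\label{th:net}
Let $P\subset\R^n$ be a convex body and $k\ge1$. There is a set of at most
$\exp\big(C(\sqrt{nk}+k)\big)$ interior points of $P$ that meets every convex set
$D\subset P$ with $\vol D\ge e^{-k}\vol P$.
\end{theorem}

\begin{proof}
Let $r=\lceil\sqrt{n/k}\,\rceil$ and $h=2+18n/r$. Let $\nu$ be the law of the mean of
$2r$ independent uniform points of $P$. For $D$ as in the statement, all these points
fall in $D$ with probability at least $e^{-2rk}$. Conditionally on this event, they
are independent and uniform in $D$. By Lemma \ref{lm:depth},
$\nu(D_h)\ge\eta:=e^{-2rk}/2$.

We next place a polytope between $D_h$ and $D$, as in \cite{Nas}. The $\eps$-net
theorem for half-spaces gives $Y\subset D$, with at most $M=\lceil Cnhe^h\rceil$
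points, which meets every closed half-space of $\mu_D$-measure at least $e^{-h}$. By
separation, $D_h\subset\conv Y\subset D$.

So every $D$ contains a polytope with at most $M$ vertices and $\nu$-measure at least
$\eta$. By the two results recalled above, all such polytopes are met by one sample
from $\nu$ of size at most $Cn^2M\ln M\cdot\eta^{-1}\ln(1/\eta)$. Almost surely, the
sample lies in the interior of $P$. The logarithm of its size is at most
$C(\ln n+h+rk)\le C(\sqrt{nk}+k)$.
\end{proof}

\subsection{The method and its complexity}

Set $k=c_1\ln^2K/(n+\ln K)$. Then $\sqrt{nk}+k\le(\sqrt{c_1}+c_1)\ln K$. We fix the
absolute constant $c_1>0$ so small that, whenever $k\ge1$, the set in Theorem
\ref{th:net} has at most $K$ points.

\medskip
\noindent\fbox{\begin{minipage}{0.96\textwidth}
{\bf Algorithm 2:} A deterministic $K$-parallel cutting-plane method
\begin{itemize}
\item[(0)] Set $P=X$;
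\item[(1)] if $k\ge1$, let $Q$ be the set given by Theorem \ref{th:net} for $P$;
otherwise let $Q$ consist of the center of gravity of $P$;
\item[(2)] obtain $f(q)$ and some $g_q\in\partial f(q)$ for all $q\in Q$; if some
$g_q=0$, stop and output $q$;
\item[(3)] replace $P$ by $\{x\in P:\inner{g_q}{x-q}\le0\mbox{ for all }q\in Q\}$;
\item[(4)] if $\vol P<\eps^n\vol X$, output the best point queried so far; otherwise
go to step 1.
\end{itemize}
\end{minipage}}
\medskip

\begin{theorem}\label{th:upper}
For $0<\eps<1$, Algorithm 2 solves \eqref{eq:problem} in at most
$1+Cn\ln(1/\eps)/\kappa$ rounds.
\end{theorem}

\begin{proof}
The interior of the new set $P$ is convex and misses $Q$. If $k\ge1$, Theorem
\ref{th:net} shows that step 3 multiplies the volume by at most $e^{-k}$. If $k<1$,
then $\kappa\le1+1/c_1$, and the factor is at most $1-1/e$ by Gr\"unbaum's inequality
\cite{Gru}. In both cases it is at most $e^{-c\kappa}$, which bounds the number of
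rounds.

The accuracy is checked as in the sequential case \cite{NY}. A stop in step 2 gives a
minimizer. Otherwise, let $x^*$ be a minimizer. By the volume test, some
$y\in x^*+\eps(X-x^*)$ lies outside the final set $P$. Then $\inner{g_q}{y-q}>0$ for
some query $q$, and $f(q)<f(y)\le f(x^*)+\eps$.
\end{proof}

Theorems \ref{th:lower} and \ref{th:upper}, with the bound $\CC\ge1$, give the main
result.

\begin{theorem}\label{th:main}
There are absolute constants $c,C>0$ such that, for all $n,K\ge1$, every convex body
$X\subset\R^n$ and $0<\eps\le1/(10n^2)$,
\[
c\Big(1+\frac{n\ln(1/\eps)}\kappa\Big)\le\CC(X,K,\eps)\le
C\Big(1+\frac{n\ln(1/\eps)}\kappa\Big),
\]
where $\kappa$ is given by \eqref{eq:kappa}. In particular,
$\CC(X,K,\eps)=\Theta(n\ln(1/\eps))$ for $K\le e^{\sqrt n}$.
\end{theorem}

\section{Concluding remarks}

At high accuracy, the best deterministic speed-up from $K$ processors has three
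regimes. It is bounded for $\ln K\le\sqrt n$. It is of order $\ln^2K/n$ for
$\sqrt n\le\ln K\le n$. Beyond that it is of order $\ln K$, until a bounded number of
rounds suffices. The first transition can be read from the large step: its length
must be of order $\sqrt{\ln(nK)}$, the worst of the $K$ resulting errors is of order
$\sigma\ln(nK)$, and this is to be compared with the effect $\sigma\sqrt n$ of the
common slope.

Some questions are not settled here. On the cube, for $n^{-2}\ll\eps\le10^{-5}$,
Theorems \ref{th:cube} and \ref{th:upper} leave a gap of at most a factor
$C\ln(2nK)$. Our upper bound counts rounds only, and we make no claim on the cost of
finding the weak nets. Finally, the base slope is chosen after the batch has been
seen, so the lower bounds do not apply to randomized methods.

\appendix
\section{Appendix}
\subsection{Chaining two resisting oracles}

\begin{proof}[Proof of Lemma \ref{lm:chain}]
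Take an $(N,\eps)$-resisting oracle and an $(N',\eps')$-resisting oracle, both of
level zero, with $\eps,\eps'\le1$. Put $r=\eps/10$. We construct an
$(N+N',r^2\eps')$-resisting oracle of level zero. The lemma then follows by
induction.

In the first $N$ rounds, let $f_j$ be the functions of the first oracle, and answer
with
\[
g_j=5r+\max\{f_j,\norm\cdot-2\}.
\]
Then $g_N=g_j$ near the points of $Q_j$, and $g_N(q)\ge5r+(\norm q-2)_+$ at all these
queries. Choose $x_1\in B$ with $f_N(x_1)\le-\eps$, so that $g_N(x_1)\le-5r$. Put
$y=(1-r)x_1$. The ball $y+rB$ lies in $B$, and $g_N\le-3r$ on it.

In the next $N'$ rounds, pass each query $q$ to the second oracle as $(q-y)/r$. If it
produces $f'_j$, answer with $\max\{g_N,h_j\}$, where
\[
h_j(x)=r^2f_j'\big((x-y)/r\big).
\]
These answers are convex and $1$-Lipschitz. The last one,
$F=\max\{g_N,h_{N'}\}$, agrees with each of them near the corresponding queries, and
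is nonnegative at these queries. The function $f'_{N'}$ is negative somewhere in $B$,
so $f'_{N'}\le\norm\cdot+1$. For a query $q$ of the first $N$ rounds, it follows that
\[
h_{N'}(q)\le r(\norm q+1)+r^2\le r(\norm q+2)<5r+(\norm q-2)_+\le g_N(q).
\]
Hence $F=g_N$ near $q$, and $F(q)\ge0$. Finally, choose $x_2\in B$ with
$f'_{N'}(x_2)\le-\eps'$. Then $F(y+rx_2)\le\max\{-3r,-r^2\eps'\}=-r^2\eps'$.
\end{proof}

\end{document}
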